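\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\conv}{conv}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ez}{\mathbf{e}_z}

\begin{document}

\title{Counting Convex Polytopes by Subset Selection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the number of combinatorial types of convex $d$-polytopes with $n$ labeled vertices. For fixed $d\geq 4$, this number was known to lie between $(n!)^{d-2-o(1)}$ and $(n!)^{d^{2}+o(1)}$. We prove that it equals $(n!)^{\kappa_d+o(1)}$, where $\kappa_d=(d+1)\lfloor d/2\rfloor-d$. The same exponent holds for simplicial polytopes. For the upper bound, we first select small subsets of inequalities that may be active together, and then count sign patterns within the selected subsets only. For the lower bound, we give an explicit construction that attains the costs of both steps at once. We also find the order of the logarithm of the count when the dimension grows with $n$.
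\end{abstract}

\section{Introduction}

Enumeration of convex polytopes is among the oldest problems of combinatorial geometry. Let $Q$ be a $d$-dimensional polytope with vertices $p_1,\dots,p_n$. Its \emph{labeled combinatorial type} is the family
\begin{equation}
\bigl\{\{i:p_i\in F\}: F\text{ is a facet of }Q\bigr\}.
\end{equation}
Let $N(n,d)$ be the number of such families, and let $N_s(n,d)$ be the number that come from simplicial polytopes. The problem is to find how fast these numbers grow with $n$. See \citet{Gr} for its early history.

In dimension three, Steinitz's theorem turns the problem into one about planar graphs, and $N(n,3)=n!\,e^{\Theta(n)}$ \citep[see, e.g.,][]{BW}. No comparable description is available for $d\geq4$. A natural substitute is to count the sign patterns of the $\binom{n}{d+1}$ determinants formed by the vertices. In this way, \citet{GP} for simplicial polytopes and \citet{Al} for all polytopes obtained the upper bound $(n!)^{d^2+o(1)}$.

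Lower bounds have been much smaller. \citet{Sh} constructed $(n!)^{1/2-o(1)}$ types. \citet{Al} raised the exponent to $d/4$, \citet{Pa} to $\lfloor d/2\rfloor$, and \citet{PPS} to $d-2$. As far as we know, $d-2$ and $d^2$ are the best previous exponents. They leave open even whether the true exponent is linear or quadratic in $d$.

In this paper, we determine the exponent in every dimension. Write
\begin{equation}
q\equiv\lfloor d/2\rfloor,\qquad \kappa_d\equiv q+d(q-1).
\end{equation}
We prove that, for fixed $d\geq4$, both $\ln N(n,d)$ and $\ln N_s(n,d)$ equal
\begin{equation}\label{main}
\kappa_d\,n\ln n+O(n\ln\ln n).
\end{equation}
For even $d$, the exponent is $\kappa_d=\binom d2$. Table \ref{tab} compares it with the earlier bounds.

\begin{table}[tbh]
\caption{Exponent of $n!$ in the number of labeled $d$-polytopes}\label{tab}
\begin{center}
\begin{tabular}{l|ccccccc}
\hline\hline
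$d$ & 4&5&6&7&8&9&10\\ \hline
previous lower bound &2&3&4&5&6&7&8\\
true value $\kappa_d$ &6&7&15&17&28&31&45\\
previous upper bound &16&25&36&49&64&81&100\\ \hline
\end{tabular}
\end{center}
\end{table}

Our upper bound argument resembles the way \citet{CL} bound the complexity of best subset binary prediction. They write a class of sparse linear threshold rules as a union over the selected covariates. Its combinatorial entropy is then at most a sum of two terms, one for the choice of the subset and one for the sign patterns that remain once the subset is fixed. We use none of their theorems, but our count of polytopes has two similar steps. The selected objects here are small sets of inequalities that may be active at the same point. Selection contributes $q$ to the exponent. It leaves about $n^q$ relevant signs in place of $n^{d+1}$, and these contribute $d(q-1)$.

The paper makes two contributions. The first is the upper bound. Its main difficulty is that an exact selection would be about as expensive as the signs that it saves. We show that a slightly enlarged selection is much cheaper and serves equally well.

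The second is the matching construction. \citet{PPS} produce many types by letting a real parameter sweep past many walls, each of which changes the type. We build polytopes in which almost all of the $dn$ real parameters can do this independently, and in which $q$ arbitrary permutations are stored as well. A simpler construction treats growing dimension. It shows that the number of polytopes with $n$ vertices, over all dimensions, is $2^{\Theta(n^3)}$.

Section \ref{sec:approach} sets up the selection scheme. Section \ref{sec:theory} states the bounds, and Section \ref{sec:construction} describes the construction. Section \ref{sec:conclusion} concludes. All proofs are given in the appendix.

\section{A Subset Selection Approach to Counting Polytopes}\label{sec:approach}

We work with inequalities rather than points. Let $[n]\equiv\{1,\dots,n\}$. By polarity, $N(n,d)$ is the number of types of polytopes
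\begin{equation}\label{P}
P=\{x\in\mathbb R^d:\ip{a_i}{x}\leq1\text{ for }i\in[n]\}
\end{equation}
whose inequalities define $n$ distinct facets. The type now lists, for each vertex, the set of facets containing it. Likewise, $N_s(n,d)$ counts the \emph{simple} polytopes, in which every vertex lies on exactly $d$ facets.

To cover polytopes that are not simple, we use the perturbation of \citet{Ch}. For $R\subset[n]$ and $t>0$, let
\begin{equation}
P_R(t)\equiv\{x:\ip{a_i}{x}\leq1+t^i\text{ for }i\in R\},\qquad P(t)\equiv P_{[n]}(t).
\end{equation}
Any $d+1$ of the vectors $a_i$ satisfy a nontrivial relation $\sum\lambda_ia_i=0$, and $\sum\lambda_i(1+t^i)$ is then a nonzero polynomial. Hence, for small $t$, no $d+1$ of the hyperplanes share a point, and $P_R(t)$ is simple whenever it is bounded. Call a $d$-set $B\subset[n]$ a \emph{basis} if its hyperplanes meet in a single point, and denote this point by $x_B(t)$. We name vertices by their bases. Given $a=(a_1,\dots,a_n)$, all combinatorial data below are constant for sufficiently small $t$ (see Lemma \ref{lem:tests}), and $t$ is always taken in that range.

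For a finite set $V\subset\mathbb R^d$, let
\begin{equation}
\mathcal H(V)\equiv\bigl\{\{v\in V:\ip uv>1\}:u\in\mathbb R^d\bigr\}
\end{equation}
be the family of traces of linear threshold rules on $V$. When $V$ is the vertex set of $P_R(t)$, put
\begin{equation}
U_i\equiv\{v\in V:\ip{a_i}{v}\geq1+t^i\},\qquad i\in[n].
\end{equation}
Since $V$ is finite, each $U_i$ belongs to $\mathcal H(V)$.

\begin{definition}
A set $R\subset[n]$ is a \emph{scaffold} for $P$ if $|R|\leq3n/\ln n$, the polyhedron $P_R(t)$ is bounded, and each of its vertices lies in at most $L\equiv\lceil(d+2)\ln^2n\rceil$ of the sets $U_i$. A \emph{selection} is a sequence $(A_1,\dots,A_n)$ with $U_i\subset A_i\subset V$ for all $i$.
\end{definition}

Given a scaffold, order $V$ lexicographically by bases and take the pulling (bottom-vertex) triangulation of $P_R(t)$. For a $d$-simplex $\tau$ of this triangulation, the selected subset of inequalities is
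\begin{equation}
\Lambda_\tau\equiv\{i\in[n]:A_i\text{ contains a vertex of }\tau\}.
\end{equation}
Every inequality outside $\Lambda_\tau$ holds strictly on all of $\tau$. We therefore examine only the following \emph{local tests}.

\begin{itemize}
\item[(T1)] For a $d$-set $B\subset\Lambda_\tau$ and $j\in\Lambda_\tau$: is $B$ a basis such that $x_B(t)$ lies in $\tau$ and satisfies inequality $j$?
\item[(T2)] For a $(d-1)$-set $E\subset\Lambda_\tau$ and $j,j'\in\Lambda_\tau$: consider the points of $\tau$ that lie on all hyperplanes in $E$ and satisfy inequalities $j$ and $j'$. Is this set empty or of diameter at most $\sqrt t$?
\end{itemize}

\begin{remark}
The tools for this scheme come from computational geometry. Scaffolds are found by the random sampling method of \citet{CS}. The sets $A_i$ are halfspace containers in the sense of \citet{BKMS}, built in the manner of the shallow cuttings of \citet{Ma92}. Their overlap is controlled by iterative reweighting, as in \citet{CW}.
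\end{remark}

\section{Theoretical Properties of the Count}\label{sec:theory}

Except in Theorem \ref{thm:growing}, the dimension $d\geq4$ is fixed and $n$ is sufficiently large. The letter $C$ and the constants in $O(\cdot)$ depend only on $d$.

\subsection{An Upper Bound in Fixed Dimension}

The scheme needs three facts. The first is that it can be started.

\begin{proposition}\label{prop:scaffold}
Every polytope \eqref{P} has a scaffold.
\end{proposition}

The second bounds the cost of selection. The number of possible traces $U_i$ can be $n^{\Omega(d^2)}$. The next result replaces them with roughly $n^q$ choices for each $i$, and increases the overlap only by a logarithmic factor.

\begin{proposition}\label{prop:selection}
Let $V\subset\mathbb R^d$ satisfy $1\leq|V|\leq n^d$. There is a collection $\mathcal M$ of at most $(Cn^q\ln n)^n$ sequences $(A_1,\dots,A_n)$ of subsets of $V$ with two properties.
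\begin{itemize}
\item[(i)] In each sequence, every point of $V$ lies in at most $CL\ln^2n$ of the sets.
\item[(ii)] If $U_1,\dots,U_n\in\mathcal H(V)$ and every point lies in at most $L$ of them, then some sequence in $\mathcal M$ has $U_i\subset A_i$ for all $i$.
\end{itemize}
\end{proposition}

The third says that the local tests lose no information.

\begin{proposition}\label{prop:local}
The labeled type of $P$ is determined by the vertex bases of a scaffold, a selection, and the outcomes of the tests (T1) and (T2).
\end{proposition}

\begin{theorem}\label{thm:upper}
For fixed $d\geq4$,
\begin{equation}\label{upper}
\ln N(n,d)\leq q\,n\ln n+d(q-1)\,n\ln n+O(n\ln\ln n).
\end{equation}
\end{theorem}

The first term in \eqref{upper} pays for the selection. The second counts the outcomes of $n^q(\ln n)^{O(1)}$ tests in $dn$ real variables. No general position assumption is made.

\subsection{A Matching Lower Bound in Fixed Dimension}

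Both terms of \eqref{upper} are necessary, already for simplicial polytopes.

\begin{theorem}\label{thm:lower}
For fixed $d\geq4$,
\begin{equation}
\ln N_s(n,d)\geq\kappa_d\,n\ln n-O(n\ln\ln n).
\end{equation}
\end{theorem}

Because $N_s(n,d)\leq N(n,d)$, Theorems \ref{thm:upper} and \ref{thm:lower} give \eqref{main}.

\begin{remark}
The automorphism group of a polytope acts freely on its complete flags, and there are at most $n^d$ of these. Each unlabeled type therefore has between $n!/n^d$ and $n!$ labelings. It follows that there are $(n!)^{\kappa_d-1+o(1)}$ unlabeled types. For example, there are $n^{5n+o(n)}$ unlabeled $4$-polytopes with $n$ vertices.
\end{remark}

\subsection{Bounds in Growing Dimension}

The error terms above depend on $d$. The next result is uniform in $d$, at the price of a constant factor. Its upper bound comes from the argument of \citet{GP} and \citet{Al}.

\begin{theorem}\label{thm:growing}
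There are absolute constants $c_1,c_2>0$ such that, for all $d\geq4$ and $n\geq4d$,
\begin{equation}
c_1d^2n\ln(n/d)\leq\ln N_s(n,d)\leq\ln N(n,d)\leq c_2d^2n\ln(n/d).
\end{equation}
Moreover, $\sum_dN(n,d)=2^{\Theta(n^3)}$.
\end{theorem}

\section{Construction via Linear Inequalities}\label{sec:construction}

We now describe the polytopes behind Theorem \ref{thm:lower}. Set
\begin{equation}
K\equiv\lceil\ln n\rceil,\quad r\equiv\lfloor n/K\rfloor,\quad m\equiv n-30qr,\quad \varepsilon\equiv50K^2(2/r)^{q-1}.
\end{equation}
Split $x\in\mathbb R^d$ into $q$ blocks $x_s\in\mathbb R^{b_s}$. Here $b_s=2$, except that $b_q=3$ when $d$ is odd. The coordinates in a block are $(u,v,z)$. In a two-dimensional block, $v$ is absent and is read as $0$. Let $\ez$ be the unit vector in the $z$ direction.

Each block will contain a convex chain far above the origin and a very small parabolic floor near the origin. A chain point in one block, together with a floor vertex in every other block, gives a candidate vertex of the polytope. Each chain point thus belongs to order $r^{q-1}$ candidates. A small number of additional inequalities remove some of the candidates, and the survivors reveal the position of the chain point to precision $\varepsilon$.

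\subsection{Convex Chains}

A \emph{chain} in $\mathbb R^b$, where $b\in\{2,3\}$, is a sequence of points $w_1,\dots,w_{m+b-1}$ with coordinates
\begin{equation}
u_k=k+\xi_k^u,\qquad v_k=(-1)^k+\xi_k^v,\qquad z_k=-u_k^2+\xi_k^z,
\end{equation}
where $\xi_k\in[-c_0,c_0]^b$. The middle equation is dropped when $b=2$.

\begin{proposition}\label{prop:chain}
There is an absolute constant $c_0\in(0,1/2)$ for which every chain has the following properties. For $p\in[m]$, the points $w_p,\dots,w_{p+b-1}$ span a hyperplane $G_p$ that is not parallel to $\ez$, and all other chain points lie strictly below $G_p$. For $b\leq k\leq m$, the hyperplanes $G_{k-b+1},\dots,G_k$ meet only in $w_k$.
\end{proposition}

A \emph{parameter} $\theta$ consists of a permutation $\pi_s$ of $[m]$ and a chain in $\mathbb R^{b_s}$ for each block $s$. We require $\xi_k\in\varepsilon\mathbb Z^{b_s}$ for $b_s\leq k\leq m$, and $\xi_k=0$ for other $k$. The number of parameters is finite and at least
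\begin{equation}\label{count}
(m!)^q\lfloor c_0/\varepsilon\rfloor^{d(m-2)}.
\end{equation}

\subsection{The Inequalities}

Choose $H>4K^2$ so large that, for every parameter, the origin lies strictly below each hyperplane $G_p+H\ez$, and each point $w_k+H\ez$ satisfies
\begin{equation}\label{high}
z>49r|u|+|v|.
\end{equation}
In block $s$, write the halfspace below $G_p+H\ez$ as $\ip{\alpha_{s,p}}{x_s}\leq1$. The \emph{main inequalities} are
\begin{equation}\label{mainineq}
\sum_{s=1}^q\ip{\alpha_{s,\pi_s(i)}}{x_s}\leq1,\qquad i\in[m].
\end{equation}
Only these depend on $\theta$.

Let $\delta>0$ be small. In each block, impose the \emph{floor inequalities}
\begin{equation}\label{floor}
z\geq(2j+1)u-j(j+1)\delta,\qquad j\in\{-1,0,\dots,24r\},
\end{equation}
together with $v+z\geq0$ if the block is three-dimensional. For $y\in\{0,\dots,24r\}$, the \emph{floor vertex} $y$ is the point $\delta(y,y^2)$ or $\delta(y,-y^2,y^2)$, according to the dimension. The slack of \eqref{floor} there is $\delta(y-j)(y-j-1)$. So exactly $b_s$ floor inequalities are tight, they are linearly independent, and the others hold strictly.

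For $g\in\{0,K,\dots,(\lfloor m/K\rfloor+1)K\}$ and $\sigma\in\{-1,1\}$, define a color
\[
c(g,\sigma)\equiv(g/K\bmod6)+6\cdot1\{\sigma=1\}\in\{0,\dots,11\}.
\]
Define also the affine functions
\begin{equation}
\varphi_{g,\sigma}(u,v,z)\equiv-z-2gu+g^2+\sigma v,\qquad \psi_h(u,v,z)\equiv(z-2hu)/\delta+h^2.
\end{equation}
At floor vertex $y$, the function $\psi_h$ equals $(y-h)^2$. For each block $s$, let $s_1<\dots<s_{q-1}$ be the other blocks. For every $(g,\sigma)$, with $c=c(g,\sigma)$, impose the \emph{gauge inequality}
\begin{equation}\label{gauge}
\varphi_{g,\sigma}(x_s-H\ez)+\frac{5K^2}{r^2}\Bigl[\psi_{2rc}(x_{s_1})+\sum_{j=2}^{q-1}(2/r)^{j-1}\psi_0(x_{s_j})\Bigr]\geq4K^2.
\end{equation}
So far there are at most $m+q(26r+7)\leq n-d-1$ inequalities.

\subsection{Recovering the Parameter from the Type}

Fix a block $s$, an index $k$ with $b_s\leq k\leq m$, and $y\in\{0,\dots,24r\}^{q-1}$. The \emph{candidate} $B_\theta(s,k,y)$ is the set of $d$ inequalities made up of
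\begin{itemize}
\item the main inequalities $i$ with $k-b_s<\pi_s(i)\leq k$, and
\item for each $j$, the floor inequalities of block $s_j$ that are tight at floor vertex $y_j$.
\end{itemize}
With $w_k$ denoting the chain point in block $s$, let
\begin{align}
\rho_c(y)&\equiv r^{-2}\Bigl[(y_1-2rc)^2+\sum_{j=2}^{q-1}(2/r)^{j-1}y_j^2\Bigr],\\
F_{g,\sigma}(w_k,y)&\equiv\varphi_{g,\sigma}(w_k)+5K^2\rho_{c(g,\sigma)}(y)-4K^2.
\end{align}

\begin{proposition}\label{prop:candidates}
Let $\delta$ be sufficiently small. For each $\theta$, we can add $d+1$ inequalities and perturb the right-hand sides so that no $d+1$ hyperplanes share a point, the feasible set $P_\theta$ is bounded, and the following holds. The candidate $B_\theta(s,k,y)$ is a vertex basis of $P_\theta$ if $F_{g,\sigma}(w_k,y)>0$ for all $(g,\sigma)$. It is not a vertex basis if $F_{g,\sigma}(w_k,y)<0$ for some $(g,\sigma)$.
\end{proposition}

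\begin{proposition}\label{prop:recover}
Each $P_\theta$ is a simple $d$-polytope. At most $e^{O(n)}$ parameters $\theta$ give the same family of vertex bases.
\end{proposition}

The two factors of \eqref{count} thus match the two terms of \eqref{upper}. The permutations supply the exponent $q$, and the chains supply $d(q-1)$.

\section{Concluding Remarks}\label{sec:conclusion}

We have determined the exponent of $n!$ in the number of $d$-polytopes with $n$ vertices. The exponent is a sum of a selection cost and a sign pattern cost, and one construction attains both.

Several finer questions remain. Our bounds differ by a factor $(\ln n)^{O(n)}$, and it is natural to ask whether this can be reduced to $e^{O(n)}$. Theorem \ref{thm:growing} does not identify the leading constant when $d$ is proportional to $n$. Finally, our construction is not designed to give neighborly polytopes, so we do not know whether they alone reach the exponent $\kappa_d$.

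\appendix

\section{Proofs of theoretical results}

Besides elementary convexity and quantifier elimination over the reals (the Tarski--Seidenberg theorem), we use two published results.

\begin{itemize}
\item[(F1)] If $M\geq k\geq2$, then $M$ real polynomials of degree at most $D$ in $k$ variables take at most $(50DM/k)^k$ sign vectors in $\{-,0,+\}^M$. See \citet{Wa}, \citet{PR} and \citet[Theorem 6.2.1]{Ma02}.
\item[(F2)] A $d$-polytope with at most $f$ facets has $O(f^q)$ vertices \citep{Mc}.
\end{itemize}

The pulling triangulation of a polytope cones its first vertex over the pulling triangulations of the facets that miss that vertex. It depends only on the face lattice and the vertex order, and it has at most one $d$-simplex per complete flag. A simple polytope has $d!$ flags per vertex. By (F2), a simple polytope with at most $f$ facets is therefore triangulated by $O(f^q)$ simplices.

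\subsection{Proofs of Propositions \ref{prop:scaffold}, \ref{prop:selection} and \ref{prop:local}}

\begin{proof}[Proof of Proposition \ref{prop:scaffold}]
Put each index into $R$ independently with probability $1/\ln n$. If $x_B(t)$ violates more than $(d+1)\ln^2n$ inequalities, then $R$ misses all of them with probability at most $n^{-d-1}$. There are at most $n^d$ bases. By Markov's inequality, $|R|\leq2n/\ln n$ with probability at least $1/2$. Hence some $R$ of this size contains a violated inequality for every such basis.

Since $P$ is bounded, the origin is interior to $\conv\{a_i\}$. By the interior version of Carath\'eodory's theorem, it is interior to the hull of at most $2d$ of these vectors. Add their indices to $R$. Then $P_R(t)$ is bounded. Each of its vertices violates at most $(d+1)\ln^2n$ inequalities and lies on exactly $d$ hyperplanes, so it belongs to at most $L$ of the sets $U_i$.
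\end{proof}

For Proposition \ref{prop:selection}, write $\mathcal H=\mathcal H(V)$. Shrinking $u$ slightly does not change its trace. So each trace has a representative off all the hyperplanes $\{u:\ip uv=1\}$, $v\in V$. These hyperplanes form at most $(|V|+1)^d$ cells, and hence
\[
\ell\equiv\ln(4|\mathcal H|)=O(\ln n).
\]

\begin{lemma}\label{lem:container}
Let $\mu$ be a probability measure on $V$, let $\gamma\in(0,1]$, and put $D\equiv4(d+1)\ell$. There is a family $\mathcal A(\mu,\gamma)$ of $O(\ell\gamma^{-q})$ subsets of $V$, each of measure at most $D\gamma$, such that every $U\in\mathcal H$ with $\mu(U)\leq\gamma$ is contained in one of them.
\end{lemma}

\begin{proof}
If $\gamma>1/4$, take $\{V\}$. Otherwise draw a sample $S$ of $\lfloor1/(2\gamma)\rfloor\geq1/(4\gamma)$ independent points from $\mu$. Call $S$ good if it meets every trace of measure greater than $4\ell\gamma$. This fails with probability at most $|\mathcal H|e^{-\ell}=1/4$. A fixed trace of measure at most $\gamma$ is missed with probability at least $1/2$. So, with probability at least $1/4$, the sample is good and misses that trace. Since $(3/4)^{4\ell}|\mathcal H|<1$, we can find at most $\lceil4\ell\rceil$ good samples such that each trace of measure at most $\gamma$ is missed by one of them.

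Fix a representative of each trace as above. Let $\Delta$ be a simplex whose interior contains all representatives and the origin. For each chosen sample $S$, consider the polytope
\[
\{u\in\Delta:\ip uv\leq1\text{ for all }v\in S\}.
\]
Its interior contains the representatives of all traces missed by $S$. Move its facets slightly inward, so that it becomes simple and still contains them. Triangulate it with $O(\gamma^{-q})$ simplices.

For each simplex, put into $\mathcal A(\mu,\gamma)$ the union of the traces of its $d+1$ vertices. Each of these traces misses the good sample $S$, so the union has measure at most $D\gamma$. If $u$ lies in the simplex and $\ip uv>1$, then $\ip{u'}v>1$ for some vertex $u'$ of the simplex. The trace of $u$ is therefore contained in the union.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:selection}]
Fix one family $\mathcal A(\mu,\gamma)$ for every pair $(\mu,\gamma)$, and let $\eta\equiv1/(8DL)$. Given $U_1,\dots,U_n$ as in (ii), we choose $A_1,\dots,A_n$ in turn. Let
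\[
f_i(v)\equiv|\{j\leq i:v\in A_j\}|,\qquad h_i(v)\equiv|\{j\leq i:v\in U_j\}|.
\]
At step $i$, put
\[
W_i\equiv\sum_{v\in V}(1+\eta)^{f_{i-1}(v)},\qquad \mu_i(v)\equiv(1+\eta)^{f_{i-1}(v)}/W_i.
\]
Let $\gamma_i$ be the smallest integer power of $2$ that is at least $\max\{\mu_i(U_i),1/n\}$. Choose $A_i\in\mathcal A(\mu_i,\gamma_i)$ with $U_i\subset A_i$. Then
\begin{equation}\label{size}
\mu_i(A_i)\leq2D\bigl(\mu_i(U_i)+1/n\bigr).
\end{equation}

Let $\mathcal M$ consist of all sequences obtained in this way, so that (ii) holds. The measure $\mu_i$ depends only on $A_1,\dots,A_{i-1}$. Summing the bound of Lemma \ref{lem:container} over the powers of $2$ in $[1/n,1]$ shows that, given these sets, there are $O(\ell n^q)$ possibilities for $A_i$. This proves the bound on $|\mathcal M|$.

For (i), consider the potential
\[
\Psi_i\equiv\sum_{v\in V}(1+\eta)^{f_i(v)}\Bigl(1-\frac1{2L}\Bigr)^{h_i(v)}.
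\]
Because $h_i(v)\leq L$, the second factor always lies in $[1/2,1]$. In particular, $W_i\leq2\Psi_{i-1}$. At step $i$, the terms in $A_i\setminus U_i$ are multiplied by $1+\eta$, the terms in $U_i$ by at most $1+\eta-1/(2L)$, and the rest are unchanged. Using \eqref{size}, we get
\[
\Psi_i-\Psi_{i-1}\leq\eta W_i\mu_i(A_i)-\frac{W_i\mu_i(U_i)}{4L}\leq\frac{W_i}{4Ln}\leq\frac{\Psi_{i-1}}n.
\]
Thus $\Psi_n\leq e|V|$, and $(1+\eta)^{f_n(v)}\leq2e|V|$ for every $v$. It follows that
\[
f_n(v)\leq2\eta^{-1}\ln(2e|V|)=O(L\ln^2n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
The vertex bases of the scaffold determine its triangulation. The selection then determines the sets $\Lambda_\tau$. We recover $P$ in three steps.

\emph{Vertices of $P(t)$.} The simplices $\tau$ cover $P(t)$, and inequalities outside $\Lambda_\tau$ are strict on $\tau$. Hence $B$ is a vertex basis of $P(t)$ if and only if, for some $\tau$, we have $B\subset\Lambda_\tau$ and (T1) holds for all $j\in\Lambda_\tau$. Two vertices are adjacent exactly when their bases share $d-1$ indices. So the graph of $P(t)$ is determined.

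\emph{Collapsing edges.} Say that the edge joining $B$ and $B'$ collapses if $x_B(0)=x_{B'}(0)$. Put $E=B\cap B'$. If $E\not\subset\Lambda_\tau$, the edge misses $\tau$. Otherwise its intersection with $\tau$ is an intersection of intervals on a line, one for each $j\in\Lambda_\tau$, and two of these intervals already determine it. Hence the intersection is empty or has length at most $\sqrt t$ if and only if (T2) holds for some $j,j'$.

A collapsing edge has length $O(t)$, so all of its pieces are shorter than $\sqrt t$. Any other edge has length bounded away from zero. The number of simplices does not depend on $t$, so one of its pieces is longer than $\sqrt t$. The tests therefore determine which edges collapse.

\emph{Vertices of $P$.} For each vertex basis $B$ of $P(t)$, the point $x_B(0)$ is a vertex of $P$. Now let $x$ be any vertex of $P$, and let $T$ be its set of tight inequalities. The polyhedron $P_T(t)$ is nonempty and pointed, and its vertices tend to $x$. For small $t$, they are exactly the vertices of $P(t)$ that tend to $x$. The graph of bounded edges of a pointed polyhedron is connected. These vertices therefore form one component of the graph of collapsing edges.

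Each $i\in T$ defines a facet of $P$ through $x$. So there is a direction $w$ with $\ip{a_i}w>0\geq\ip{a_j}w$ for all $j\in T\setminus\{i\}$. Moving along $w$ inside $P_T(t)$, we reach hyperplane $i$. The corresponding face is nonempty and pointed, so it has a vertex. Hence $T$ is the union of the bases in the component. These unions are the type of $P$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}

By a \emph{test} we mean a statement about $t$ and $O(1)$ of the pairs $(a_i,1+t^i)$, given by a first-order formula over the reals. The formula comes from a finite list that depends only on $d$. Both (T1) and (T2) are tests, since $\tau$ is described by $d+1$ bases.

\begin{lemma}\label{lem:tests}
Given $a$, the outcome of a test is constant for all sufficiently small $t>0$. If $M$ tests together involve only $k$ of the vectors $a_i$, then these limiting outcomes take at most $(C(1+M/k))^{dk}$ joint values as $a$ varies.
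\end{lemma}

\begin{proof}
By quantifier elimination, each formula is a Boolean combination of sign conditions on $O(1)$ polynomials of degree $O(1)$. After the substitution of $1+t^i$, each becomes a polynomial in $t$ with $O(1)$ terms. The coefficients of these terms are polynomials of degree $O(1)$ in $a$. The sign for small $t$ is that of the lowest nonvanishing coefficient, or zero if all coefficients vanish. Apply (F1) to these $O(M)$ coefficient polynomials in $dk$ variables, adding dummy polynomials if necessary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
For each type, fix a realization $P$ and a scaffold $R$. We record three pieces of data.

First, record $R$, the set $V$ of vertex bases of $P_R(t)$, and $\mathcal H(V)$ as a family of sets of bases. Whether a $d$-set is a vertex basis is decided by $|R|$ tests. A subset $U$ of $V$ belongs to $\mathcal H(V)$ if and only if $\conv U$ is disjoint from $\conv(\{0\}\cup(V\setminus U))$. By Carath\'eodory's theorem, this is decided by tests involving at most $d+1$ vertices on each side. So $V$ and $\mathcal H(V)$ are determined by $n^{O(1)}$ tests that involve only indices in $R$. By Lemma \ref{lem:tests}, the first record has at most
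\[
2^n\exp\bigl(O(|R|\ln n)\bigr)=e^{O(n)}
\]
possible values.

The conclusion of Proposition \ref{prop:selection} concerns only the abstract set system $(V,\mathcal H(V))$. We may thus fix one collection $\mathcal M$ for each value of the first record. Second, record a member of $\mathcal M$ that is a selection for $P$. There are at most $(Cn^q\ln n)^n$ choices.

These two records fix the list of local tests. There are $O(n^q)$ simplices $\tau$, and $|\Lambda_\tau|=O(\ln^4n)$ by Proposition \ref{prop:selection}(i). The list therefore contains $n^q(\ln n)^{O(1)}$ tests. Third, record their outcomes. By Lemma \ref{lem:tests}, there are at most $\bigl(n^{q-1}(\ln n)^{O(1)}\bigr)^{dn}$ possibilities.

By Proposition \ref{prop:local}, the three records determine the type. Multiplying the three counts proves \eqref{upper}.
\end{proof}

\subsection{Proofs of Propositions \ref{prop:chain}, \ref{prop:candidates} and \ref{prop:recover}}

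\begin{proof}[Proof of Proposition \ref{prop:chain}]
Fix $k$ and use the affine coordinates
\[
\bar u=u-k,\qquad \bar v=(-1)^kv,\qquad \zeta=-z-2ku+k^2.
\]
At $w_j$ we have $\zeta=\bar u^2-\xi_j^z$. For given $(u,v)$, a larger $\zeta$ means a lower point.

Suppose first that all $\xi_j$ vanish. For $b=2$, the line through $w_k$ and $w_{k+1}$ is $\zeta=\bar u$. For $b=3$, the plane through $w_{k-1},w_k,w_{k+1}$ is $\zeta=(1-\bar v)/2$. In both cases, at every other chain point $w_{k+i}$, the value of $\zeta$ exceeds the right-hand side by at least $i^2/2$.

The coefficients of the right-hand side solve a nonsingular linear system that does not depend on $k$. Perturbations of size $c_0$ change them by $O(c_0)$. They therefore change the excess at $w_{k+i}$ by $O(c_0(1+|i|))$, with absolute constants. For small $c_0$, all excesses stay positive. This proves the first assertion.

Let $f_p$ be a nonzero affine function that vanishes on $G_p$. For $b=2$, the lines $G_{k-1}$ and $G_k$ are distinct, so they meet only in $w_k$. For $b=3$, suppose $\lambda_1f_{k-2}+\lambda_2f_{k-1}+\lambda_3f_k=0$. Evaluation at $w_{k+1}$ gives $\lambda_1=0$, and evaluation at $w_{k-1}$ gives $\lambda_3=0$. Then $\lambda_2=0$ as well. All three functions vanish at $w_k$, so their linear parts are independent.
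\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:candidates}]
Set the $d$ inequalities of $B_\theta(s,k,y)$ to equality. The floor equations place each $x_{s_j}$ at floor vertex $y_j$, which tends to $0$ with $\delta$. By Proposition \ref{prop:chain}, the main equations then determine $x_s$ uniquely, and $x_s\to w_k+H\ez$ as $\delta\to0$. We check the other inequalities at this point for small $\delta$.

The remaining main inequalities hold strictly by Proposition \ref{prop:chain}. The floor inequalities of block $s$ hold strictly by \eqref{high}. The remaining floor inequalities of the other blocks hold strictly by construction.

Consider a gauge inequality of a block $s'\neq s$. Its first term tends to $H+g^2>4K^2$. Each $\psi$ term is either a square or, for block $s$, positive by \eqref{high}, since $2h\leq44r$. So this inequality holds strictly. Finally, the slack of the gauge inequality $(g,\sigma)$ of block $s$ tends to $F_{g,\sigma}(w_k,y)$.

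There are finitely many parameters and candidates, so one $\delta$ works for all. Add the $d+1$ inequalities of a simplex whose interior contains all candidate points. Then perturb the right-hand sides generically. If the perturbation is small enough, all strict inequalities and strict violations at the candidate points persist.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:recover}]
At a chain point, $\varphi_{g,\sigma}(w_k)=(u_k-g)^2-\xi_k^z+\sigma v_k$. Since $c_0<1/2$ and $K\geq2$, we have
\begin{equation}\label{phi}
\begin{aligned}
\varphi_{g,\sigma}(w_k)&\geq-2&&\text{always},\\
\varphi_{g,\sigma}(w_k)&\leq3K^2&&\text{if }|k-g|\leq K,\\
\varphi_{g,\sigma}(w_k)&>4K^2&&\text{if }|k-g|\geq5K.
\end{aligned}
\end{equation}
Also $\rho_c(y)\geq0$, and $\rho_c(y)\geq1$ when $|y_1-2rc|\geq r$. Therefore
\begin{equation}\label{inactive}
F_{g,\sigma}(w_k,y)>0\quad\text{if}\quad|y_1-2r\,c(g,\sigma)|\geq r\quad\text{or}\quad|k-g|\geq5K.
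\end{equation}

\emph{The permutations.} Let $y^\circ=(r,0,\dots,0)$. By \eqref{inactive} and Proposition \ref{prop:candidates}, every candidate $B_\theta(s,k,y^\circ)$ is a vertex basis. Exactly $d$ independent inequalities are tight at each vertex, so $P_\theta$ is a simple $d$-polytope.

For fixed $s$, these vertices lie on the $b_s$-dimensional face where the floor inequalities specified by $y^\circ$ are tight. This face is a polygon or a simple $3$-polytope with at most $n$ facets, so it has at most $2n$ vertices. Define a graph on $[m]$ by joining two main inequalities if both are tight at some vertex of the face. The graph is determined by the vertex bases of $P_\theta$, and it has at most $6n$ edges.

The sequence $\pi_s^{-1}(1),\dots,\pi_s^{-1}(m)$ is a Hamiltonian path in this graph. The number of such paths is at most $m$ times the product of the degrees. By the arithmetic--geometric mean inequality, this is at most $m(12n/m)^m=e^{O(n)}$. The vertex bases thus leave $e^{O(n)}$ possibilities for $(\pi_1,\dots,\pi_q)$.

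\emph{The chains.} It remains to show that two different parameters $\theta,\theta'$ with the same permutations give different vertex bases. In some block $s$, their chains have $w_k\neq w_k'$ with $b_s\leq k\leq m$. Let $g_0=K\lfloor k/K\rfloor$.

We claim that one of $\varphi_{g_0,1}$, $\varphi_{g_0,-1}$ and $\varphi_{g_0+K,1}$ differs by at least $\varepsilon/4$ between $w_k$ and $w_k'$. At these two points,
\begin{gather*}
\varphi_{g_0,1}-\varphi_{g_0+K,1}=2Ku+\text{const},\qquad \varphi_{g_0,1}-\varphi_{g_0,-1}=2v,\\
\xi^z=(u-g_0)^2+v-\varphi_{g_0,1},\qquad |u-g_0|\leq K.
\end{gather*}
If the claim failed, then $u$, $v$ and $\xi^z$ would differ by less than $\varepsilon/(4K)$, $\varepsilon/4$ and $\varepsilon$, respectively. This is impossible for distinct points $\xi_k,\xi_k'$ of $\varepsilon\mathbb Z^{b_s}$.

After exchanging $\theta$ and $\theta'$ if necessary, we thus have $(g,\sigma)$ with
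\[
|k-g|\leq K\quad\text{and}\quad\varphi_{g,\sigma}(w_k)\geq\varphi_{g,\sigma}(w_k')+\varepsilon/4.
\]
Let $c=c(g,\sigma)$. By \eqref{phi}, the midpoint of the two values is $4K^2-5K^2\lambda$ for some $\lambda\in[0,1]$.

The numbers $(j/r)^2$, $0\leq j\leq r$, have gaps at most $2/r$. Subtract from $\lambda$ the largest of them that does not exceed it, multiply the remainder by $r/2$, and repeat. After $q-1$ steps this gives $y$ with
\[
0\leq y_1-2rc\leq r,\qquad 0\leq y_j\leq r\ \ (j\geq2),\qquad |\rho_c(y)-\lambda|\leq(2/r)^{q-1}.
\]
Since $5K^2(2/r)^{q-1}<\varepsilon/8$, it follows that
\[
F_{g,\sigma}(w_k,y)>0>F_{g,\sigma}(w_k',y).
\]
A pair $(g',\sigma')$ of another color $c'$ has $|y_1-2rc'|\geq r$. Any other pair of color $c$ has $|g'-g|\geq6K$, and hence $|k-g'|\geq5K$. By \eqref{inactive}, $F_{g',\sigma'}(w_k,y)>0$ in both cases.

The permutations agree, so $B_\theta(s,k,y)=B_{\theta'}(s,k,y)$ as sets of labels. By Proposition \ref{prop:candidates}, this set is a vertex basis of $P_\theta$ but not of $P_{\theta'}$.
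\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}

Some inequalities in the construction may be redundant. The following lemma shows that this costs little.

\begin{lemma}\label{lem:redundant}
Consider systems of inequalities with distinct labels in $[n]$ that define $d$-polytopes and have no $d+1$ hyperplanes through a point. They give at most $2^nN_s(n,d)$ different families of vertex bases.
\end{lemma}

\begin{proof}
Each such polytope is simple, and the labels that occur in its vertex bases are exactly those of its facets. The family is determined by this set of $f\leq n$ labels and by one of $N_s(f,d)$ types. It remains to see that $N_s(f,d)$ is nondecreasing in $f$. Cutting off a vertex with a new facet labeled $f+1$ gives a simple polytope. The original type is recovered by merging the vertices of that facet and dropping its label, so the operation is injective.
\end{proof}

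\begin{proof}[Proof of Theorem \ref{thm:lower}]
By \eqref{count}, Proposition \ref{prop:recover} and Lemma \ref{lem:redundant},
\[
\ln N_s(n,d)\geq q\ln m!+d(m-2)\ln\lfloor c_0/\varepsilon\rfloor-O(n).
\]
We have $m=n-O(n/\ln n)$, so $\ln m!=n\ln n-O(n)$. Since $q\geq2$, we also have $\ln\lfloor c_0/\varepsilon\rfloor=(q-1)\ln n-O(\ln\ln n)$. The theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:growing}}

The lower bound combines facet splitting \citep{Ba} with the classical induction for counting threshold functions \citep{Mu}.

\begin{proof}[Proof of Theorem \ref{thm:growing}]
The type of $\conv\{p_1,\dots,p_n\}$ is determined by the signs of $M=\binom n{d+1}$ determinants of degree $d$ in $dn$ variables. By (F1),
\[
N(n,d)\leq\bigl(50d\max\{1,M/(dn)\}\bigr)^{dn}.
\]
The estimates $M\leq(en/d)^{d+1}$ and $M\leq2^n$ give the two upper bounds.

For $4\leq d<20$, the lower bound follows from Theorem \ref{thm:lower} when $n$ is large, and from $N_s(n,d)\geq2$ for the finitely many remaining $n$. So let $d\geq20$ and put $p=\lfloor(n-2)/(2q)\rfloor$. Then $p\geq3$ and $p\geq n/(2d)\geq\sqrt{n/d}$.

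Let $T_k$ be the number of sign patterns of affine functions that vanish nowhere on the grid $\{0,\dots,p-1\}^k$. Each pattern is represented by a function $h$ with distinct values on the grid. As $\lambda$ runs over generic real numbers, $h+\lambda y_{k+1}$ keeps this pattern on the layer $y_{k+1}=0$ and takes $p^k+1$ patterns on the layer $y_{k+1}=1$. Hence $T_{k+1}\geq p^kT_k$, and
\[
T_{q-1}\geq p^{(q-1)(q-2)/2}.
\]

Take the product of $q$ copies of the polygon $\conv\{(y,y^2):y=0,\dots,p-1\}$, and multiply by a segment if $d$ is odd. This is a simple $d$-polytope. Let $F$ be one of the $qp$ facets that come from a polygon edge, with inequality $f_F\geq0$. Choose an affine function $h_F$ of the first coordinates of the other $q-1$ polygons that vanishes nowhere on the grid. For each such $F$, add the inequality $f_F+\delta h_F\geq0$, with label $F'$. There are now at most $2qp+2\leq n$ inequalities.

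Let $x$ be a vertex of the product, and let $\delta>0$ be small. Near $x$, the inequality $F'$ is the stronger of the pair exactly when $h_F(x)<0$. Consider the bases obtained from that of $x$ by replacing some labels $F$ by $F'$. The one that always takes the stronger inequality is a vertex basis at which all other inequalities are strict. Each of the others gives a strictly infeasible point. These facts survive a small generic perturbation of the right-hand sides.

Every grid point is the projection of a vertex of $F$. So the vertex bases determine the sign pattern of every $h_F$. By Lemma \ref{lem:redundant} and $qp\geq n/6$,
\[
\ln N_s(n,d)\geq qp\ln T_{q-1}-n\ln2\geq\frac{(q-1)(q-2)}{24}\,n\ln(n/d)-n\ln2.
\]
For $q\geq10$ and $n\geq4d$, the first term on the right is at least twice the second. This proves the lower bound. Taking $d=\lfloor n/4\rfloor$ gives $\sum_dN(n,d)\geq2^{\Omega(n^3)}$.
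\end{proof}

\end{document}
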